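\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Birational cancellation for conic bundles]
{Birational cancellation for conic bundles with large discriminant}
\author{Claude}
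\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conic bundle $X$ over a field of characteristic zero is determined birationally by $X\times\PP^m$ as soon as its discriminant is large in terms of $\dim X$ and $m$. This solves Zariski's cancellation problem with $m$ variables for all surfaces, apart from del Pezzo surfaces and geometrically rational conic bundles with a bounded number of singular fibers.
\end{abstract}

\maketitle

\section{Introduction}

The birational cancellation problem of Zariski asks whether a function field can be recovered from a purely transcendental extension of it. Let us call a variety $X$ over a field $k$ \emph{$m$-cancellative} if every variety $X'$ such that $X'\times\PP^m$ is birational to $X\times\PP^m$ is itself birational to $X$. Curves and non-uniruled varieties have this property for all $m$. See \cite{Nag,Dev} for the classical results and \cite{Ohm} for the history of the question.

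Over a non-closed field the problem is already difficult for geometrically rational surfaces. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS} found an irrational conic bundle $S$ with four singular fibers such that $S\times\PP^3$ is rational, and Shepherd-Barron \cite{SB} replaced $\PP^3$ by $\PP^2$. Tschinkel and Zhang \cite{TZ} have recently obtained further stably rational surfaces among quartic del Pezzo surfaces. These examples come from the rationality of certain torsors under tori, and universal torsors over conic bundles are now known not to be stably rational in general \cite{UT}. This leaves open which conic bundles are cancellative.

For $m=0$ the birational geometry of conic bundles with many singular fibers is well understood. Iskovskikh showed that a minimal geometrically rational conic bundle surface with $K_S^2\le 0$ has only one conic bundle structure, see \cite{Isk96}. Sarkisov \cite{Sar} proved the same for a standard conic bundle over a base $B$ of any dimension, when the discriminant $\Delta$ satisfies $|4K_B+\Delta|\neq\emptyset$. These theorems do not apply to $X\times\PP^m$, which has many conic bundle structures. We show that a condition of the same shape nevertheless controls this product. Our main result is the following.

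\begin{theorem}\label{thm:main}
For every $n$ there is a number $\eps(n)>0$ with the following property. Let $k$ be a field of characteristic zero, and let $X$ be a conic bundle over a smooth projective $k$-variety $B$ whose discriminant $\Delta$ has normal crossings. Assume that $\dim X+m\le n$ and that $K_B+\eps(n)\Delta$ is pseudoeffective. Then $X$ is $m$-cancellative, and every birational automorphism of $X\times\PP^m$ descends to $B$.
\end{theorem}

Here the discriminant is the ramification divisor of the generic conic. No generality assumption is made on $X$. For instance, the theorem applies to every standard conic bundle over $\PP^2$ whose discriminant has degree at least $3/\eps(m+3)$. Combining Theorem \ref{thm:main} with the classification of minimal surfaces, we obtain the following.

\begin{theorem}\label{thm:surfaces}
For every $m$ there is a number $c(m)$ with the following property. Let $S$ be a minimal smooth projective surface over a field of characteristic zero. Then $S$ is $m$-cancellative, unless it is geometrically rational and $K_S^2>-c(m)$.
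\end{theorem}

The possible exceptions are thus del Pezzo surfaces and conic bundles with fewer than $c(m)+8$ geometric singular fibers. By \cite{BCSS,SB} there are exceptions for every $m\ge2$. We do not determine them, and we do not decide whether there are any for $m=1$. Our constants come from Birkar's boundedness theorem \cite{Bir} and are not explicit.

Both theorems follow from a version of Sarkisov's theorem in which the conic is replaced by an arbitrary rationally connected variety.

\begin{theorem}\label{thm:rigid}
For every $n$ there is a number $\eps(n)>0$ with the following property. Let $B$ be a smooth projective variety over a field $k$ of characteristic zero. Let $\alpha\in\Br k(B)$ be a class whose ramification divisor $\Delta$ has normal crossings, and assume that $K_B+\eps(n)\Delta$ is pseudoeffective. Let $f\colon W\rat B$ be a fibration with rationally connected generic fiber, such that $\dim W\le n$ and $\alpha$ vanishes in $\Br k(W)$. Then $f$ factors through every fibration $g\colon W\rat T$ whose generic fiber is birational over $k(T)$ to a Fano variety with canonical singularities.
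\end{theorem}

We compare $f$ and $g$ by walking along the boundary of the pseudoeffective cone, which is how Hacon and McKernan construct Sarkisov links \cite{HM}. The links cannot be listed in this generality. Instead, each step of the walk produces two fibrations on a variety of smaller dimension, and we argue by induction. The class $\alpha$ no longer vanishes on that variety. We keep track of it by using its ramification divisor as a boundary, an idea due to Chan and Ingalls \cite{CI}. The main point is that this boundary stays bounded along the fibers of the second fibration.

\subsection*{Notations}
Fields have characteristic zero and varieties are geometrically integral. A \emph{fibration} is a dominant rational map with geometrically integral generic fiber. A \emph{contraction} is a fibration which is a morphism of normal projective varieties. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. Rational connectedness and singularities are tested over an algebraic closure. A pair is \emph{$\frac12$-lc} if all its log discrepancies are at least $\frac12$.

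An extension $L/K$ is \emph{rationally connected} if $L$ is the function field of a smooth projective rationally connected $K$-variety, possibly a point. In that case $M/K$ is rationally connected for every intermediate field $M$.

\section{Basics on Brauer classes and conic bundles}

\subsection{Ramification}
Let $Z$ be a normal variety over a field $K$, and let $\alpha\in\Br K(Z)$. Each prime divisor $P\subset Z$ gives a residue $\partial_P\alpha\in H^1(K(P),\QQ/\ZZ)$, which depends only on the valuation of $P$. If $Z'\to Z$ is dominant and a prime divisor $P'\subset Z'$ dominates $P$ with multiplicity $e$, then
\begin{equation}\label{eq:res}
\partial_{P'}\alpha=e\cdot(\partial_P\alpha)|_{K(P')}.
\end{equation}
We refer to \cite[\S1.4]{CTS} for these facts. We use the same letter for a class and for its images in larger fields.

The \emph{ramification divisor} $\Delta_Z$ is the sum of the finitely many $P$ with $\partial_P\alpha\neq0$. Every projective model of $K(Z)$ is dominated by a smooth projective one on which this divisor has simple normal crossings. For a birational contraction $\varphi\colon Z\rat Y$ we have $\varphi_*\Delta_Z=\Delta_Y$. If $\alpha$ comes from the base of a fibration, no component of $\Delta_Z$ dominates that base.

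\begin{lemma}\label{lem:discrep}
Let $p\colon Z'\to Z$ be a birational morphism of smooth projective varieties. If $\Delta_Z$ has normal crossings and $0\le\delta\le\frac12$, then
\[
K_{Z'}+\delta\Delta_{Z'}-p^*(K_Z+\delta\Delta_Z)
\]
is effective and $p$-exceptional.
\end{lemma}

\begin{proof}
The divisor is exceptional because $p_*\Delta_{Z'}=\Delta_Z$. Its coefficient along an exceptional prime divisor $E$ is at least the discrepancy
\[
a(E,Z,\delta\Delta_Z)=(1-\delta)\,a(E,Z,0)+\delta\,a(E,Z,\Delta_Z)\ge(1-\delta)-\delta\ge0.\qedhere
\]
\end{proof}

\subsection{Conic bundles}
A smooth conic $C$ over $K$ is determined up to isomorphism by its class $[C]\in\Br K$. By a theorem of Witt, the kernel of $\Br K\to\Br K(C)$ is $\{0,[C]\}$, see \cite[\S\S1.4, 5.4]{GS}. A \emph{conic bundle} over $B$ is a fibration whose generic fiber is a smooth conic, and its \emph{discriminant} is the ramification divisor on $B$ of the class of that conic.

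We will use the following classification, see \cite{Isk79} and \cite[III.2]{Kol}.

\begin{prop}\label{prop:class}
A minimal smooth projective surface $S$ is of one of the following types:
\begin{enumerate}
\item $K_S$ is nef;
\item $S$ is a del Pezzo surface;
\item $S$ is a relatively minimal conic bundle over a smooth projective curve $B$. The singular fibers are those over the discriminant $\Delta$, and $K_S^2=8(1-g(B))-\deg\Delta$.
\end{enumerate}
\end{prop}

\section{Basics on adjoint divisors}

\subsection{Iitaka fields}
A $\QQ$-divisor $D$ on a smooth projective $K$-variety $Z$ is \emph{$\QQ$-effective} if some positive multiple of it has a nonzero section. Its \emph{Iitaka field} $K(D)\subset K(Z)$ is then generated over $K$ by the ratios of two sections of a multiple of $D$. This field is algebraically closed in $K(Z)$, and its transcendence degree is smaller than $\dim Z$ unless $D$ is big.

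\begin{lemma}\label{lem:lift}
Let $f\colon Z\to B$ be a contraction of smooth projective $k$-varieties with generic fiber $Z_\eta$, and let $H$ be ample on $B$. Let $D$ be a $\QQ$-divisor such that $D|_{Z_\eta}$ is $\QQ$-effective and not big. For $N\gg0$, the divisor $D+Nf^*H$ is $\QQ$-effective and not big, and its Iitaka field is that of $D|_{Z_\eta}$. In particular this field contains $k(B)$.
\end{lemma}

\begin{proof}
Choose finitely many sections of some $lD|_{Z_\eta}$ whose ratios generate the Iitaka field over $k(B)$. They extend to sections of $l(D+Nf^*H)$ for large $N$. After increasing $N$, their products with the sections of a very ample multiple of $H$ give ratios which generate the same field over $k$. The other inclusion and the failure of bigness follow by restriction to $Z_\eta$.
\end{proof}

\subsection{Models}
Let $Z$ be a smooth projective $K$-variety and $\Delta$ a reduced divisor with simple normal crossings. Fix a rational number $0<\delta\le\frac12$ and two big and semiample $\QQ$-divisors $A'$, $A''$. For $u,v\ge0$, not both zero, set
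\begin{equation}\label{eq:adjoint}
D(u,v)=K_Z+\delta\Delta+uA'+vA''.
\end{equation}
When $u$ and $v$ are rational, Bertini's theorem gives an effective $A\sim_\QQ uA'+vA''$ such that $(Z,\delta\Delta+A)$ is $\frac12$-lc.

A birational contraction $\varphi\colon Z\rat Y$ onto a normal projective variety is a \emph{semiample model} of a $\QQ$-divisor $D$ if $\varphi_*D$ is $\QQ$-Cartier and semiample, and if on a common resolution $p\colon Z'\to Z$, $q\colon Z'\to Y$ the divisor $p^*D-q^*\varphi_*D$ is effective and $q$-exceptional. In that case $K(D)$ is the function field of the base of the contraction defined by $\varphi_*D$.

\begin{prop}\label{prop:models}
Let $\Pi\subset\RR_{\ge0}^2\setminus\{0\}$ be a convex rational polygon, and let $E\subset\Pi$ be the set where $D(u,v)$ is pseudoeffective. Assume that $E$ has nonempty interior. Then $E$ is a finite union of convex rational polygons $E_j$, and for each $j$ there is a map $\varphi_j\colon Z\rat Y_j$, defined over $K$, which is a semiample model of $D(u,v)$ for all rational $(u,v)\in E_j$.
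\end{prop}

\begin{proof}
The divisors at the vertices of $\Pi$ are $\QQ$-linearly equivalent to log canonical divisors of klt pairs with big boundary. Their multigraded section ring is therefore finitely generated \cite[Cor.~1.1.9]{BCHM}. The divisors in the interior of $E$ are big, so the support of this ring, which is closed, is the cone over $E$. Over $\overline K$ the statement is now \cite[Thm.~4.2]{KKL}, where $\varphi_j$ is the ample model of any rational divisor in the interior of $E_j$. An ample model is the $\Proj$ of a section ring, so it is defined over $K$.
\end{proof}

\begin{remark}\label{rmk:threshold}
Suppose that $K_Z+\delta\Delta$ is not pseudoeffective and that $A$ is ample. There is a unique $t>0$ such that $K_Z+\delta\Delta+tA$ is pseudoeffective and not big. Taking $A'=A''=A$ above, we see that $t$ is rational, and that this divisor has a semiample model and is $\QQ$-effective.
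\end{remark}

\subsection{Boundedness}
Consider a collection of embedded varieties, possibly with subvarieties and rational maps, over varying fields. We call it \emph{bounded} if its members are described by a bounded number of polynomials of bounded degree in a bounded number of variables. A member over $K$ is then the fiber over a $K$-point of a fixed family over a $\QQ$-scheme of finite type.

We use Noetherian induction in the usual way. Suppose that a construction is available over every field under constructible hypotheses, and that it spreads out from the generic point of a family. Performing it at the generic points of the parameter scheme, and repeating on the closed subset that is left, we perform it in a bounded way on all members. This applies for example to log resolutions and to generic smoothness, and it requires no extension of the ground field.

\begin{theorem}[{Birkar \cite[Thm.~1.1, Cor.~1.2]{Bir}}]\label{thm:BAB}
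Fix $n$, and consider varieties of dimension at most $n$ over algebraically closed fields.
\begin{enumerate}
\item The $\frac12$-lc Fano varieties are bounded. In particular, there are $l$ and $v$, depending only on $n$, such that $-lK$ is a very ample Cartier divisor and $\vol(-K)\le v$ for all of them.
\item The projective varieties $G$ which carry a $\frac12$-lc pair $(G,\Theta)$ with $\Theta$ big and $K_G+\Theta\sim_\QQ0$ are bounded.
\end{enumerate}
\end{theorem}

\section{Bounded fibrations and the definition of the complexity}

The varieties in Theorem \ref{thm:rigid} are not bounded, but the generic fiber of $g$ is. The following definition records this in a form which takes the Brauer class into account.

\begin{definition}\label{def:complexity}
Let $L/K$ be the function field of a variety, and let $\alpha\in\Br L$. We say that $(L/K,\alpha)$ has \emph{complexity at most $d$} if $L=K(U)$ for a smooth closed subvariety $U\subset\Aff^d_K$ whose ideal is generated in degree at most $d$, and such that $\Delta_U=0$.
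\end{definition}

\begin{lemma}\label{lem:quotient}
For every $d$ there is $d'$ with the following property. Let $(L/K,\alpha)$ and $U$ be as in Definition \ref{def:complexity}. Let $M\subset L$ be a subfield which is algebraically closed in $L$, and is generated over $K$ by at most $d$ quotients of polynomials of degree at most $d$. If $\beta\in\Br M$ has image $\alpha$, then $(M/K,\beta)$ has complexity at most $d'$.
\end{lemma}

\begin{proof}
The generators of $M$ define a fibration $U\rat V\subset\Aff^d$, and these fibrations are bounded. There are dense open subsets $U'\subset U$ and $V'\subset V$ such that $V'$ is smooth and affine, and $U'\to V'$ is smooth and surjective with geometrically integral fibers. By Noetherian induction we can choose $V'$, with a closed embedding in an affine space, in a bounded way.

Let $P\subset V'$ be a prime divisor. Its preimage $P'\subset U'$ is a prime divisor of multiplicity one, and $K(P)$ is algebraically closed in $K(P')$. Hence $H^1(K(P),\QQ/\ZZ)\to H^1(K(P'),\QQ/\ZZ)$ is injective. Since $\partial_{P'}\alpha=0$, formula \eqref{eq:res} gives $\partial_P\beta=0$.
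\end{proof}

\begin{lemma}\label{lem:endpoint}
For every $d$ there are a rational number $0<\delta\le\frac12$ and an integer $d_1$ with the following property. Let $L/K$ be a nontrivial rationally connected extension, and let $(L/K,\alpha)$ have complexity at most $d$. Then $L/K$ has a smooth projective model $F$, with an ample $\QQ$-divisor $H$, such that:
\begin{enumerate}
\item $\Delta_F$ has simple normal crossings;
\item $D=K_F+\delta\Delta_F+H$ is $\QQ$-effective and not big;
\item if $\beta\in\Br K(D)$ has image $\alpha$, then $(K(D)/K,\beta)$ has complexity at most $d_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be as in Definition \ref{def:complexity}. Choose in a bounded way a smooth projective compactification $F$ of $U$ with simple normal crossing boundary, and a very ample divisor $H_0$ on $F$. The divisor $\Delta_F$ is contained in the boundary, so (1) holds and the triples $(F,H_0,\Delta_F)$ are bounded.

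The variety $F_{\overline K}$ is uniruled, and by Noetherian induction it contains a free rational curve $\Gamma$ of bounded degree. We have $K_F\cdot\Gamma\le-2$, while $\Delta_F\cdot\Gamma$ is bounded. So there is $\delta$, depending only on $d$, such that $K_F+\delta\Delta_F$ is not pseudoeffective. Remark \ref{rmk:threshold} gives $H=tH_0$ satisfying (2).

At a generic point of the parameter scheme, take the number $t$, a semiample model of $D$, and the contraction that $D$ defines on it. These data spread out, and over a dense open subset they compute $t$ and $K(D)$ for every fiber. By Noetherian induction, $K(D)$ is generated by a bounded number of rational functions of bounded degree on $U$. Now (3) follows from Lemma \ref{lem:quotient}.
\end{proof}

\section{Fibrations of Fano type}

In this section we bound the complexity of the fibrations which appear at the intermediate steps of the walk.

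\begin{prop}\label{prop:fano}
For every $n$ and every $\delta>0$ there is $d_2$ with the following property. Let $(G,\Theta)$ be a projective $\frac12$-lc pair over $K$, with $\dim G\le n$, $\Theta$ big and $K_G+\Theta\sim_\QQ0$. Let $h\colon G\to F$ be a contraction, and let $\alpha\in\Br K(F)$ satisfy $\delta\Delta_G\le\Theta$. Then $K(F)/K$ is rationally connected, and $(K(F)/K,\alpha)$ has complexity at most $d_2$.
\end{prop}

\begin{proof}
Let $\widetilde G$ be a small $\QQ$-factorialization of $G_{\overline K}$. It is of Fano type, hence rationally connected \cite{Zh}. This gives the first assertion. Below, all bounds depend only on $n$ and $\delta$.

\medskip

{\bf A bounded model of $G$ over $K$.}
The divisor $-K_{\widetilde G}$ is big, and its section ring is finitely generated \cite[Cor.~1.3.2]{BCHM}. We therefore have a birational contraction
\[
\varphi\colon G\rat G^\flat=\Proj\bigoplus_{i\ge0}H^0(G,-iK_G)
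\]
defined over $K$, with $-K_{G^\flat}$ ample. As $K_G+\Theta\sim_\QQ0$, the pair $(G^\flat,\varphi_*\Theta)$ has the same log discrepancies as $(G,\Theta)$. So $G^\flat$ is a $\frac12$-lc Fano variety. With $l$ and $v$ as in Theorem \ref{thm:BAB}, the system $|-lK_G|$ defines $\varphi$ together with a bounded embedding $G^\flat\subset\PP^N_K$, and
\begin{equation}\label{eq:volume}
\vol(-K_G)\le v.
\end{equation}

We have $\delta\Delta_{G^\flat}\le\varphi_*\Theta\sim_\QQ-K_{G^\flat}$, so $\Delta_{G^\flat}$ has bounded degree. Remove from $G^\flat$ a hypersurface section of bounded degree, defined over $K$, which contains $\Delta_{G^\flat}$ and the singular locus. What remains is a bounded smooth affine variety $U$ with $\Delta_U=0$. If $h$ is birational we are done. Otherwise, by Lemma \ref{lem:quotient}, it suffices to generate $K(F)$ by a bounded number of rational functions of bounded degree on $G^\flat$.

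\medskip

{\bf The degree of the fibers.}
We now work over $\overline K$, and write $h$ also for the contraction of $\widetilde G$. By Theorem \ref{thm:BAB}(2), there is a very ample divisor $H$ which gives a bounded embedding of $\widetilde G$. In such a family, the condition that $|-lK|$ define a birational map is constructible, and the resulting maps $\varphi$ are bounded. At a generic point of the locus where this condition holds, $-K$ is big, so $-aK-H$ is linearly equivalent to an effective divisor for some $a>0$. This spreads out, and by Noetherian induction $a$ can be taken bounded.

Let $\Phi\subset\widetilde G$ be a general fiber of $h$, of dimension $e>0$. The pair $(\Phi,\Theta|_\Phi)$ is $\frac12$-lc, its boundary is big, and $K_\Phi+\Theta|_\Phi\sim_\QQ0$. Hence \eqref{eq:volume} applies to $\Phi$, and
\[
H^e\cdot\Phi\le a^e\vol(-K_\Phi)\le a^ev.
\]

\medskip

{\bf The family of fibers.}
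Let $F^\circ\subset F_{\overline K}$ be a dense open subset over which $h$ is flat with integral fibers. Let $\mathcal C$ be an irreducible component of the Chow variety of $\widetilde G$ which contains these fibers. If $L$ is ample on $F$, every cycle $\Gamma$ in $\mathcal C$ satisfies $h^*L\cdot H^{e-1}\cdot\Gamma=0$. So $h$ maps each component of $\Gamma$ to a point. A general $\Gamma$ meets $h^{-1}(F^\circ)$, hence contains a fiber, and it equals that fiber because the degrees agree.

The general fibers of $h$ thus form a dense subset of a component of the Chow variety of cycles of bounded degree on $\widetilde G$. Such components and their universal cycles are bounded, and so are the maps $\varphi$. Consequently the rational map
\[
\psi\colon G^\flat\rat\operatorname{Chow}(\PP^N),
\]
which sends a general point to the Chow form of the transform of the fiber through it, is given by a bounded number of forms of bounded degree.

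The map $\psi$ is defined over $K$, because $G^\flat$ and the subfield $K(F)$ are. The tuples of forms of a given degree which are proportional to $\psi$ on $G^\flat$ form a vector space defined over $K$, so the forms can be chosen over $K$. Finally, $\psi$ is constant on general fibers and separates them, so the ratios of these forms generate $K(F)$.
\end{proof}

\section{Comparison of two fibrations}

We can now prove a statement which contains Theorem \ref{thm:rigid} and is suited to induction.

\begin{prop}\label{prop:compare}
For all $n$ and $d$ there is $\eps(n,d)>0$ with the following property. Let $B$ be a smooth projective $k$-variety and $\alpha\in\Br k(B)$. Assume that $\Delta_B$ has normal crossings and that $K_B+\eps(n,d)\Delta_B$ is pseudoeffective. Let $f\colon Z\rat B$ and $g\colon Z\rat T$ be fibrations with rationally connected generic fibers. If $\dim Z\le n$ and $(k(Z)/k(T),\alpha)$ has complexity at most $d$, then $k(B)\subset k(T)$.
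\end{prop}

\begin{proof}
We argue by induction on $n$, for all $d$ at once. The case $n=0$ is trivial. Let $\delta$ and $d_1$ be given by Lemma \ref{lem:endpoint}, and let $d_2$ be given by Proposition \ref{prop:fano} for $n$ and $\delta$. Set
\[
\eps(n,d)=\min\{\delta,\ \eps(n-1,d_1),\ \eps(n-1,d_2)\}.
\]
The divisor $K_B+\eps\Delta_B$ stays pseudoeffective when $\eps$ increases. So the induction hypothesis is available for $(B,\alpha)$, with complexity $d_1$ or $d_2$. We may assume that $g$ is not birational and that $T$ is smooth and projective.

\medskip

{\bf The divisor attached to $g$.}
Apply Lemma \ref{lem:endpoint} to $k(Z)/k(T)$ to get $F$ and $H$, and let $M$ be the Iitaka field of $K_F+\delta\Delta_F+H$. Embed $F$ in $\PP^N_{k(T)}$ by a multiple of $H$, and take its closure in $\PP^N\times T$. We replace $Z$ by a resolution of this closure on which $f$ is a morphism and $\Delta_Z$ has simple normal crossings.

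The pull-back of a suitable ample $\QQ$-divisor on $\PP^N\times T$ is big and semiample on $Z$, and restricts to the pull-back of $H$ on the generic fiber of $g$. Add to it a large multiple of an ample divisor from $T$, and call the sum $A''$. By Lemma \ref{lem:discrep}, applied over $k(T)$, and Lemma \ref{lem:lift}, the divisor
\[
D''=K_Z+\delta\Delta_Z+A''
\]
is $\QQ$-effective and not big, and $k(D'')=M$.

Since $A''$ is big, $K_Z+\delta\Delta_Z$ is not pseudoeffective. As $K_B+\delta\Delta_B$ is pseudoeffective, Lemma \ref{lem:discrep} shows that $f$ is not birational.

\medskip

{\bf The divisor attached to $f$.}
The generic fiber of $f$ is rationally connected of positive dimension, and it does not meet $\Delta_Z$. So the restriction of $K_Z+\delta\Delta_Z$ to it is not pseudoeffective. Remark \ref{rmk:threshold} and Lemma \ref{lem:lift} give an ample $\QQ$-divisor $A'$ on $Z$ such that
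\[
D'=K_Z+\delta\Delta_Z+A'
\]
is $\QQ$-effective and not big, and $k(B)\subset k(D')$.

\medskip

{\bf The path from $D'$ to $D''$.}
Consider the divisors $D(u,v)$ of \eqref{eq:adjoint}, with $\Delta=\Delta_Z$. They are not pseudoeffective near the origin, and by convexity they are pseudoeffective for $u+v\ge1$. Since $A'$ and $A''$ are big, each ray from the origin in the positive quadrant contains exactly one point where $D(u,v)$ is pseudoeffective and not big.

Apply Proposition \ref{prop:models} to $\Pi=\{u,v\ge0,\ \eta\le u+v\le2\}$, for a small rational $\eta>0$. The points just described form a polygonal path from $(1,0)$ to $(0,1)$ in the boundary of $E$. Subdividing it, we obtain $\QQ$-divisors
\[
D'=D_0,\ D_1,\ \dots,\ D_s=D''
\]
such that each segment $[D_{i-1},D_i]$ lies in one polygon $E_j$ and contains no big divisor.

\medskip

{\bf One step along the path.}
We claim that $k(B)\subset k(D_i)$ for all $i$. This holds for $i=0$. Assume that it holds for $i-1$, and let $\varphi\colon Z\rat Y$ be a common semiample model of the rational divisors in $[D_{i-1},D_i]$. The semiample divisors $\varphi_*(D_{i-1}+D_i)$ and $\varphi_*D_i$ define contractions
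\[
Y\longrightarrow R_1\longrightarrow R_0,\qquad k(R_1)=k(D_{i-1}+D_i),\quad k(R_0)=k(D_i).
\]
As $D_i$ is $\QQ$-effective, we have $k(B)\subset k(D_{i-1})\subset k(R_1)$. The extension $k(R_1)/k(B)$ is rationally connected, being contained in $k(Z)/k(B)$. Moreover $\dim R_1<\dim Z$, because $D_{i-1}+D_i$ is not big.

Write $D_i\sim_\QQ K_Z+\delta\Delta_Z+A$, with $A$ effective and big and $(Z,\delta\Delta_Z+A)$ a $\frac12$-lc pair. Put $\Theta=\delta\Delta_Y+\varphi_*A$. Since $\varphi$ is a semiample model of $D_i$, the pair $(Y,\Theta)$ is $\frac12$-lc, and $K_Y+\Theta$ is $\QQ$-linearly equivalent to a pull-back from $R_0$.

Let $G$ be the generic fiber of $Y\to R_0$. Then $(G,\Theta|_G)$ and the contraction of $G$ onto the generic fiber of $R_1\to R_0$ satisfy the hypotheses of Proposition \ref{prop:fano}. Hence $k(R_1)/k(R_0)$ is rationally connected, and $(k(R_1)/k(R_0),\alpha)$ has complexity at most $d_2$. The induction hypothesis, applied to $R_1\rat B$ and $R_1\to R_0$, gives $k(B)\subset k(R_0)=k(D_i)$. This proves the claim.

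\medskip

{\bf The last step.}
For $i=s$ we get $k(B)\subset M$. The field $M$ also contains $k(T)$, and its transcendence degree over $k$ is smaller than $\dim Z$. The extensions $M/k(B)$ and $M/k(T)$ are rationally connected. By Lemma \ref{lem:endpoint}(3), the complexity of $(M/k(T),\alpha)$ is at most $d_1$. The induction hypothesis, applied to a model of $M$, gives $k(B)\subset k(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $G$ be a Fano model of the generic fiber of $g$ with canonical singularities. It is rationally connected \cite{Zh}, and by Theorem \ref{thm:BAB}(1) the divisor $-lK_G$ gives a bounded embedding of $G$ over $k(T)$. Remove a hypersurface section of bounded degree which contains the singular locus. Since $\alpha$ vanishes in $\Br k(W)$, this shows that $(k(W)/k(T),\alpha)$ has complexity at most some $d$ depending only on $n$. We take $\eps(n)=\eps(n,d)$ and apply Proposition \ref{prop:compare}.
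\end{proof}

\section{Cancellation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the constant $\eps(n)$ of Theorem \ref{thm:rigid}. Put $K=k(B)$, let $C$ be the generic fiber of $X$ over $B$, and let $\alpha=[C]$. The fibration of $W=X\times\PP^m$ over $B$ has generic fiber $C\times\PP^m$, which is rationally connected and splits $\alpha$.

Suppose that $W$ is birational to $X'\times\PP^m$. The induced fibration $W\rat X'$ has generic fiber birational to $\PP^m$, so Theorem \ref{thm:rigid} gives $K\subset k(X')$. Hence $k(X')=K(C')$ for a smooth projective curve $C'$ over $K$, and $C'\times\PP^m$ is birational to $C\times\PP^m$ over $K$. In particular $C'$ is rationally connected, so it is a conic. The Brauer group of a field injects into that of a purely transcendental extension. By Witt's theorem,
\[
\{0,[C]\}=\ker\bigl(\Br K\to\Br k(W)\bigr)=\{0,[C']\}.
\]
Therefore $C\simeq C'$, and $X$ is birational to $X'$.

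Now let $\sigma$ be a birational automorphism of $W$. The fibration defined by the subfield $\sigma^*K$ has generic fiber birational to the product of a conic and $\PP^m$, which is a smooth Fano variety. Theorem \ref{thm:rigid} gives $K\subset\sigma^*K$. The same holds for $\sigma^{-1}$, so $\sigma^*K=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Set $\eps=\eps(m+2)$ and $c(m)=2/\eps$. We go through the cases of Proposition \ref{prop:class}.

Assume that $K_S$ is nef and that $S\times\PP^m$ is birational to $S'\times\PP^m$. Theorem \ref{thm:rigid}, with $B=S$ and $\alpha=0$, gives $k(S)\subset k(S')$. This extension is algebraic and $k(S)$ is algebraically closed in $k(S\times\PP^m)$, so the two fields coincide.

Del Pezzo surfaces are geometrically rational with $K_S^2>0$, so they are among the allowed exceptions.

Assume finally that $S$ is a relatively minimal conic bundle over a curve $B$. If $g(B)\ge1$, then $K_B+\eps\Delta$ is pseudoeffective. If $g(B)=0$, then $S$ is geometrically rational, and we may assume that $K_S^2\le-c(m)$. In that case $\deg\Delta=8-K_S^2>2/\eps$, so $K_B+\eps\Delta$ has positive degree. In both cases Theorem \ref{thm:main} applies.
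\end{proof}

The generic fiber of a Mori fiber space is a Fano variety with terminal singularities. So Theorem \ref{thm:rigid} also gives the following.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, let $Y\to T$ be a Mori fiber space with $Y$ birational to $X\times\PP^m$. Then the induced map $Y\rat B$ factors through $T$.
\end{corollary}

\begin{thebibliography}{BCHM}

\bibitem[BCSS]{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. 121 (1985), 283--318.

\bibitem[Bir]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

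\bibitem[CI]{CI} D.~Chan, C.~Ingalls, \emph{The minimal model program for orders over surfaces}, Invent. Math. 161 (2005), 427--452.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene, A.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Dev]{Dev} J.~K.~Deveney, \emph{Ruled function fields}, Proc. Amer. Math. Soc. 86 (1982), 213--215.

\bibitem[GS]{GS} P.~Gille, T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[HM]{HM} C.~Hacon, J.~McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013), 389--405.

\bibitem[Isk79]{Isk79} V.~A.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 19--43.

\bibitem[Isk96]{Isk96} V.~A.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996), 585--652.

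\bibitem[KKL]{KKL} A.-S.~Kaloghiros, A.~K\"uronya, V.~Lazi\'c, \emph{Finite generation and geography of models}, in: Minimal models and extremal rays (Kyoto, 2011), Adv. Stud. Pure Math. 70 (2016), 215--245.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Nag]{Nag} M.~Nagata, \emph{A theorem on valuation rings and its applications}, Nagoya Math. J. 29 (1967), 85--91.

\bibitem[Ohm]{Ohm} J.~Ohm, \emph{On ruled fields}, S\'em. Th\'eor. Nombres Bordeaux (2) 1 (1989), 27--49.

\bibitem[Sar]{Sar} V.~G.~Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 371--408.

\bibitem[SB]{SB} N.~I.~Shepherd-Barron, \emph{Stably rational irrational varieties}, in: The Fano Conference, Univ. Torino, 2004, 693--700.

\bibitem[TZ]{TZ} Yu.~Tschinkel, Zh.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

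\bibitem[UT]{UT} \emph{Stably irrational universal torsors over geometrically rational surfaces}, preprint, arXiv:2612.51127.

\bibitem[Zh]{Zh} Q.~Zhang, \emph{Rational connectedness of log $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006), 131--142.

\end{thebibliography}

\end{document}
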